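\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\ks}{ks}

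\title{Stabilizing exotic diffeomorphisms, and the Dehn twist on a sum of two Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a diffeomorphism of a compact oriented four-manifold which
is topologically isotopic to the identity becomes smoothly so after
summing with enough copies of $\CP\cs\CPb$, whatever the fundamental
group. Copies of $S^2\times S^2$ suffice if the universal cover is not
spin. The Dehn twist on a sum of two Enriques surfaces shows that they
do not suffice in general.
\end{abstract}

\section{Introduction}

A diffeomorphism of a smooth $4$-manifold $X$ is \emph{exotic} if it is
isotopic to the identity through homeomorphisms but not through
diffeomorphisms. After an isotopy, any orientation-preserving
diffeomorphism fixes a ball, and it then extends by the identity to a
connected sum $X\cs Z$. The extension is called a \emph{stabilization}
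if $Z$ is a sum of copies of $S=S^2\times S^2$, and we call it a
\emph{twisted stabilization} if $Z$ is a sum of copies of $\CP\cs\CPb$.
When $X$ is simply connected, every exotic diffeomorphism has a
stabilization which is smoothly isotopic to the identity
\cite{Kreck-isotopy,Quinn,GGHKP,Gabai}. Our main result removes the
hypothesis on the fundamental group.

\begin{theorem}\label{thm:main}
Let $X$ be a compact, connected, oriented, smooth $4$-manifold. Let $f$
be a diffeomorphism of $X$ which is topologically isotopic to the
identity, relative to the boundary. Then $f$ has a twisted stabilization
which is smoothly isotopic to the identity, relative to the boundary. If
the universal cover of $X$ is not spin, then $f$ also has an ordinary
stabilization with this property.
\end{theorem}

This is the counterpart for diffeomorphisms of Gompf's theorem
\cite{Gompf} that homeomorphic compact $4$-manifolds become
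diffeomorphic after twisted stabilization. Orson, Powell and
Randal-Williams asked whether topologically isotopic diffeomorphisms are
always stably isotopic \cite[Question~1.1]{OPR}. A positive answer was
known for free fundamental groups \cite{KK}, and for groups satisfying
conditions on $H_1$, on $\Wh_2$ and on an assembly map in $L$-theory
\cite[Corollary~E]{OPR}. Theorem~\ref{thm:main} gives a positive answer
for every group, provided the universal cover is not spin.

That proviso cannot be dropped, and the reason is a Dehn twist. Recall
that the Dehn twist on a connected sum rotates the $3$-spheres in the
neck by a non-contractible loop in $\SO(4)$. Kronheimer and Mrowka
\cite{KM} showed that it is exotic on a sum of two $K3$ surfaces, and
Lin \cite{Lin} showed that it remains so after one stabilization. We
replace $K3$ by its quotient. For odd $n\ge1$, let $Y_n=E(n)_{2,2}$ be
the elliptic surface over $S^2$ with Euler number $12n$ and two double
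fibers. Its fundamental group is $\Z/2$, and $Y_1$ is an Enriques
surface.

\begin{theorem}\label{thm:Dehn}
Let $\delta$ be the Dehn twist on the neck of $Y_n\cs(Y_n\cs kS)$, with
$n\geq 1$ odd and $k\ge0$.
\begin{enumerate}
\item[(a)] The diffeomorphism $\delta$ is never smoothly isotopic, or
even smoothly pseudo-isotopic, to the identity.
\item[(b)] There is a constant $k_0$ such that $\delta$ is topologically
isotopic to the identity whenever $n+k\ge k_0$.
\end{enumerate}
In particular, for large $n$ the Dehn twist on $Y_n\cs Y_n$ is exotic,
and no stabilization of it is smoothly isotopic to the identity.
\end{theorem}

The closest earlier result is \cite[Theorem~A]{OPR}. It gives inexplicit
diffeomorphisms of stabilized aspherical manifolds which are
topologically \emph{pseudo}-isotopic to the identity but not stably
smoothly so. The exotic Dehn twists of \cite{KM,Lin,BK,Konno} are
detected by Seiberg--Witten theory and disappear after enough
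stabilizations. The proof of Theorem~\ref{thm:Dehn} uses no gauge theory.

Our starting point is the Kirby--Siebenmann class of a topological
isotopy, which lies in $H_2(X;\F)$. By \cite{OPR}, it is stably the only
obstruction to smoothing. The new ingredient is a way to realize any
class by an isotopy. We drag non-smoothable summands around loops in
$X$, moving them in pairs so that each step is a diffeomorphism, and we
arrange that all but one of the summands retrace their paths. The use of
such summands to produce stably exotic behavior goes back to Kreck
\cite{Kreck-exotic}; see also \cite{Teichner}. The construction also
bounds what can survive ordinary stabilization. For $\partial
X\neq\emptyset$, write $\cK(X)$ for the kernel of
\[
 \varinjlim_k \pi_0\Diff(X\cs kS,\partial)\longrightarrow
 \varinjlim_k \pi_0\Homeo(X\cs kS,\partial).
\]

\begin{proposition}\label{prop:kernel}
The group $\cK(X)$ is a quotient of $H_2(\pi_1(X);\F)$.
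\end{proposition}

\section{Smoothing isotopies}\label{sec:smoothing}

All our $4$-manifolds are compact, connected and oriented.
Diffeomorphisms, homeomorphisms and (pseudo-)isotopies preserve
orientation and are the identity near the boundary. Homology and
cohomology have coefficients $\F$ unless others are shown. We write
$Z^\circ$ for a closed manifold $Z$ with an open ball removed, and
$\ks(Z)\in\F$ for its Kirby--Siebenmann invariant. If $X$ has boundary,
we form $X\cs Z$ at a ball in a collar of the boundary, where the maps
under discussion are the identity.

Let $\Fr(X)$ be the oriented frame bundle. Dragging a ball around a loop
in $\Fr(X)$, and replacing the ball by $Z^\circ$, gives a diffeomorphism
of $X\cs Z$. For the non-trivial loop in a fiber of $\Fr(X)$, this is
the Dehn twist $\delta_Z$, which we regard as supported in $Z^\circ$. We
use two standard facts. First, $\delta_{Z\cs Z'}$ is isotopic to
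$\delta_Z\delta_{Z'}$, as one sees by rotating a ball about a plane
through two smaller balls. Second, $\delta_Z$ is smoothly trivial in
$Z^\circ$ if $Z$ has an effective circle action with a fixed surface.
This applies to $S$ and to $\CP$.

Suppose $X$ is smooth, and let $G$ be a topological pseudo-isotopy from
the identity to a diffeomorphism $f$. Then $G$ identifies $X\times S^1$
with the mapping torus of $f$, so it gives a smooth structure on
$\partial(X\times D^2)$. The obstruction to extending this structure is
a class
\[
 \KS(G)\in H^4(X\times D^2,\partial)\cong H_2(X).
\]
It vanishes when $G$ is smooth, it is additive under composition
\cite[Lemma~2.2]{OPR}, and it is natural under extension by the
identity.

\begin{theorem}[\cite{OPR,Gabai}]\label{thm:smoothing}
Suppose that $\partial X\ne\emptyset$ and $\KS(G)=0$. If $G$ is an
isotopy, or if $\Wh_2(\pi_1(X))=0$, then $f$ is smoothly isotopic to the
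identity on $X\cs kS$ for some $k$.
\end{theorem}

The first case is \cite[Corollary~C]{OPR}, which uses \cite{Gabai} and
\cite{GN}. The second combines \cite[Theorem~B]{OPR} with
\cite[Theorem~2.5]{Gabai}.

\begin{remark}
Those references allow $f$ to be isotoped in any way so as to fix the
balls at which the sums are made. Any such stabilization differs from
ours by dragging the new summands around loops $\gamma_i$ in $\Fr(X)$.
This multiplies the $i$th free summand of $\pi_2(X\cs kS)$ by the image
of $\gamma_i$ in $\pi_1(X)$, whereas our extension of $f$ acts trivially
on $\pi_2$. If the stabilization is isotopic to the identity, these
images are therefore trivial. The discrepancy is then a product of
twists $\delta_S$, and so is trivial too.
\end{remark}

We also need the topological theory of simply connected manifolds.

\begin{theorem}\label{thm:simply}
Let $Z$ and $Z'$ be closed simply connected topological $4$-manifolds.
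\begin{enumerate}
\item[(a)] If $\ks(Z)=\ks(Z')$, then any isometry of their intersection
forms is induced by a homeomorphism $Z^\circ\to Z'^\circ$ which is the
identity on the boundary.
\item[(b)] A homeomorphism of $Z^\circ$ acting trivially on $H_2(Z;\Z)$
is isotopic to the identity. In particular this holds for $\delta_Z$.
\item[(c)] If $Z$ is smooth, then every class in $H_2(Z^\circ)$ is
$\KS(G)$ for some loop $G$ in $\Homeo(Z^\circ,\partial)$.
\end{enumerate}
\end{theorem}

Part (a) is Freedman's theorem \cite[Theorem~10.1]{FQ}. Part (b) is due
to Perron and Quinn \cite{Perron,Quinn,GGHKP}, in the relative form of
\cite{OP}. For (c), the case of the trivial group in
\cite[Theorem~2.3(D)]{OPR} realizes the class by a pseudo-isotopy from
the identity to itself. The pseudo-isotopy theorem of Perron and Quinn
deforms this, relative to the boundary, to an isotopy.

The next lemma reduces Theorem~\ref{thm:main} to manifolds with boundary.

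\begin{lemma}\label{lem:ball}
Let $X$ be closed, and let $f$ be a diffeomorphism topologically
isotopic to the identity. After a smooth isotopy, $f$ fixes a ball and
is topologically isotopic to the identity relative to that ball.
\end{lemma}

\begin{proof}
Make $f$ fix a ball. The topological isotopy restricts to a loop of
embeddings of the open ball in $X$. The space of such embeddings has the
homotopy type of the oriented topological frame bundle, and
$\Top(4)/O(4)$ is $2$-connected \cite[Section~8.7]{FQ}. So the loop is
homotopic to one coming from $\Fr(X)$. After composing $f$ with the
result of dragging the ball smoothly around the inverse loop, we may
assume that the loop is null-homotopic. The isotopy extension theorem
\cite{EK} then deforms the isotopy to one which fixes a smaller ball.
\end{proof}

\section{Calculation for a family of connected sums}\label{sec:family}

\begin{definition}\label{def:split}
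A \emph{fourfold splitting} of a closed, simply connected, smooth
$4$-manifold $Z$ is a homeomorphism $\varphi:Z\to Z_1\cs Z_2\cs Z_3\cs
Z_4$ with two properties. Each $Z_i$ has $\ks(Z_i)=1$. For each pair
$i<j\le3$, there is a \emph{smooth} decomposition $Z=K_{ij}\cs K'_{ij}$
in which $H_2(K_{ij};\Z)$ corresponds under $\varphi$ to
$H_2(Z_i;\Z)\oplus H_2(Z_j;\Z)$.
\end{definition}

\begin{example}\label{ex:CP}
Let $Z=4\CP$, and let each $Z_i$ be the non-smoothable manifold homotopy
equivalent to $\CP$. Theorem~\ref{thm:simply}(a) gives a homeomorphism
$\varphi$ which matches the four generators. We take $K_{ij}$ to be the
sum of the $i$th and $j$th copies of $\CP$.
\end{example}

\begin{example}\label{ex:S}
The manifold $Z=mS$ has a fourfold splitting for large $m$. Let
$K=K3\cs3S$. By Wall's stabilization theorem \cite{Wall-h}, $K$ is a
smooth connected summand of $Z$ once $m$ is large. Choose three
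orthogonal copies of the form $-E_8\oplus3H$ in $H_2(Z;\Z)$, where $H$
is the hyperbolic plane. Let $Z_1,Z_2,Z_3$ realize them, and let $Z_4$
realize their orthogonal complement. Each $Z_i$ is spin with signature
$8$ mod $16$, so $\ks(Z_i)=1$. The sum of any two of the three copies is
isometric to $H_2(K;\Z)$, and for large $m$ its complement is
indefinite. It is therefore the image of $H_2(K;\Z)$ under an isometry
of $H_2(Z;\Z)$. This isometry is induced by a diffeomorphism
\cite{Wall-diff}, which provides the summand $K_{ij}$.
\end{example}

\begin{proposition}\label{prop:realize}
Let $X$ be a smooth $4$-manifold with non-empty boundary, let $Z$ have a
fourfold splitting, and let $x\in H_2(X)$. Then there is a
diffeomorphism $g$ of $X'=X\cs Z$ and a topological isotopy $G$ from the
identity to $g$ with $\KS(G)=x$. We can take $g$ to be the identity if
$Z$ is as in Example~\ref{ex:CP}, or if $x$ is represented by a map of
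$S^2$.
\end{proposition}

\begin{proof}
Let $B\subset X$ be the ball which is replaced by $Z^\circ$, and choose
disjoint balls $D_1,\dots,D_4$ in its interior. Use $\varphi$ to
identify $Z^\circ$ with the result of replacing each $D_i\subset B$ by
$Z_i^\circ$. Let $\cC$ be the space of smooth orientation-preserving
embeddings of $\bigsqcup D_i$ in the interior of $X$, based at the
inclusion. Replacing the four embedded balls by the $Z_i^\circ$ gives a
topological fiber bundle
\[
 \cE\to\cC
\]
with fiber $X'$, which is smooth away from the $Z_i^\circ$. Fixed maps
$Z_i^\circ\to D_i$, equal to the identity on the boundary, define a map
$c:\cE\to X$. Up to homotopy, $\cC$ is the complement in $\Fr(X)^4$ of
the locus where two of the points coincide, and this locus has
codimension $4$. So loops and null-homotopies in $\cC$ can be prescribed
separately for each ball.

We first show that $\cE$ can be smoothed over certain loops. For
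$i<j\le3$, choose disjoint balls $B_{ij}$ and $B'_{ij}$ in $B$, the
first containing $D_i\cup D_j$ and the second containing the other two.
The smooth manifold $Z^\circ$ is obtained from $B$ by replacing these
balls by $K_{ij}^\circ$ and $K'^\circ_{ij}$. Both $Z_i\cs Z_j$ and the
sum of the other two summands have $\ks=0$. By
Theorem~\ref{thm:simply}(a), we can therefore identify $K_{ij}^\circ$
and $K'^\circ_{ij}$ with the corresponding topological pieces, inducing
the same map on homology as $\varphi$. By Theorem~\ref{thm:simply}(b),
the resulting homeomorphism of $Z^\circ$ is isotopic to $\varphi$.

Given a loop $\gamma$ in $\Fr(X)$, drag $B_{ij}$ around $\gamma$,
avoiding $B'_{ij}$. This defines a diffeomorphism $A_{ij}(\gamma)$ of
$X'$. It also defines a loop $\gamma_{ij}$ in $\cC$, in which the $i$th
and $j$th balls follow $\gamma$ and the other two stay still. By the
previous paragraph, the restriction of $\cE$ to $\gamma_{ij}$ is
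isomorphic to the mapping torus of $A_{ij}(\gamma)$. The isomorphism is
the given one over the base point, and it is the identity outside a
neighborhood of $B$ and the path of $\gamma$. Next let $\rho$ be the
loop in $\cC$ which rotates $D_1$ once about a plane. Its monodromy is
$\delta_{Z_1}$. By Theorem~\ref{thm:simply}(b), the restriction of $\cE$
to $\rho$ is trivial, by an isomorphism supported in $B$.

Now represent $x$ by a map of a closed, connected, non-orientable
surface. Write the surface as a polygon with boundary word
$a_1^2\cdots a_r^2$. We may suppose that the images of the $a_l$ are
based in $B$, and that they lie with $B$ in a $1$-handlebody $U$ in the
interior of $X$. Lift $a_l$ to a loop $\gamma^l$ in $\Fr(U)$, and
consider the loop
\[
 \ell=\Bigl(\prod_{l=1}^r
 \gamma^l_{12}\,\gamma^l_{13}\,(\gamma^l_{23})^{-1}\Bigr)\,\rho^w
\]
in $\cC$, with $w\in\{0,1\}$. The second and third balls follow each
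$\gamma^l$ once forwards and once backwards, and the fourth does not
move. Their paths are thus null-homotopic in $\Fr(U)$. The first ball
follows $(\gamma^1)^2\cdots(\gamma^r)^2$ and then rotates $w$ times. For
a suitable $w$, its path bounds a lift of the polygon to $\Fr(X)$. So
$\ell$ bounds a disk in $\cC$. If $s_i:(D^2,S^1)\to(X,U)$ is the track
of the center of the $i$th ball, then in $H_2(X,U)$ we have
\begin{equation}\label{eq:tracks}
 [s_1]=x,\qquad [s_2]=[s_3]=[s_4]=0.
\end{equation}

Let $E\to D^2$ be the pull-back of $\cE$ to this disk. Over $S^1$ we
have identified $E$ with the mapping torus of the diffeomorphism
\[
 g=\prod_{l=1}^r
 A_{12}(\gamma^l)\,A_{13}(\gamma^l)\,A_{23}(\gamma^l)^{-1},
\]
where composition is ordered as for monodromies. A trivialization of $E$
gives a topological isotopy $G$ from the identity to $g$. The class
$\KS(G)$ is the obstruction to extending the smooth structure of
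$\partial E$ over $E$.

To compute it, let $E_U\subset\partial E$ be the part of $E|_{S^1}$
which $c$ maps to $U$, and let $\partial_0E$ be the closure of the rest
of $\partial E$. The image of $\KS(G)$ in
\[
 H_2(E,E_U)\cong H^4(E,\partial_0E)
\]
is the obstruction to extending the smooth structure of $\partial_0E$
alone. That structure is the standard one, so it extends over the
complement of the four pieces $Z_i^\circ\times D^2$. On the $i$th piece
the obstruction is $\ks(Z_i)=1$, as an element of
$H^4(Z_i^\circ\times D^2,\partial Z_i^\circ\times D^2)=\F$. Its dual is
the disk $\{\mathrm{pt}\}\times D^2$. Applying $c$ and using
\eqref{eq:tracks}, we find
\[
 c_*\KS(G)=[s_1]+[s_2]+[s_3]+[s_4]=x\quad\text{in }H_2(X,U).
\]
Since $H_2(U)=0$, the same equality holds in $H_2(X)$. Thus
$\KS(G)=x+z$ for some $z\in H_2(Z^\circ)$. We remove $z$ by composing
with a loop from Theorem~\ref{thm:simply}(c).

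It remains to consider the two special cases. In each of them $g$ is
smoothly isotopic to the identity, and following $G$ by such an isotopy
does not change $\KS(G)$. If $x$ is spherical, we can take $r=1$ and
$\gamma^1$ constant, so that $g$ is the identity. In
Example~\ref{ex:CP} there is a second, \emph{smooth} bundle over $\cC$,
obtained by replacing each of the four balls by $(\CP)^\circ$. Its
monodromy around $\gamma_{ij}$ is $A_{ij}(\gamma)$. Its monodromy around
$\rho$ is $\delta_{\CP}$, which is smoothly trivial. Since $\ell$ is
null-homotopic, $g$ is smoothly trivial too.
\end{proof}

\section{Twisted stabilization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ball} we may assume that $\partial X\ne\emptyset$.
Proposition~\ref{prop:realize} and Theorem~\ref{thm:simply}(c) show that
\begin{equation}\label{eq:onto}
 \KS:\pi_1\Homeo(X',\partial)\to H_2(X')\quad\text{is onto}
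\end{equation}
whenever $X'$ has boundary and has $4\CP$ as a smooth connected summand.
Take $X'=X\cs4\CP$, and extend $f$ and its topological isotopy by the
identity. By \eqref{eq:onto}, we can compose the isotopy with a loop so
as to make its class $\KS$ vanish. Theorem~\ref{thm:smoothing} then
shows that $f$ is smoothly isotopic to the identity on
$X\cs4\CP\cs kS$ for some $k$. Since
$4\CP\cs kS\cs4\CPb\cong(k+4)(\CP\cs\CPb)$, this proves the first
assertion.

Suppose now that the universal cover is not spin, so that $w_2(X)$ is
non-zero on some $2$-sphere. Sweeping a trivial circle across this
sphere interchanges its two framings, and hence
$X\cs S\cong X\cs\CP\cs\CPb$. It follows that $X'=X\cs4S$ has $4\CP$ as
a summand. So \eqref{eq:onto} holds for this $X'$, and the same argument
applies to the extension of $f$ to $X\cs4S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
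Let $x\in H_2(X\cs kS)$. By Proposition~\ref{prop:realize} and
Example~\ref{ex:S}, some further stabilization carries a diffeomorphism
$g$ and a topological isotopy $G$ from the identity to $g$ with
$\KS(G)=x$. By additivity and Theorem~\ref{thm:smoothing}, the class of
$g$ in $\cK(X)$ depends only on $x$. We obtain a homomorphism
\[
 \varinjlim_k H_2(X\cs kS)\to\cK(X),
\]
which is onto by the definition of $\cK(X)$. It vanishes on spherical
classes, by the last part of Proposition~\ref{prop:realize}. The
quotient of $H_2(X\cs kS)$ by the spherical classes is $H_2(\pi_1(X))$.
\end{proof}

\section{Sums of Enriques surfaces}

The surface $Y_n$ has signature $-8n$. If $F_1$ and $F_2$ are its double
fibers, then its canonical class is $2(n-1)F_1+(F_2-F_1)$, and $F_2-F_1$
has order $2$; see \cite[Chapter~3]{GS}. So $w_2(Y_n)$ is the reduction
of a torsion class. The same is true of $Y_n\cs kS$, and
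Theorem~\ref{thm:Dehn}(a) is a special case of the following
proposition.

\begin{proposition}\label{prop:smooth}
Let $M_1$ and $M_2$ be closed smooth $4$-manifolds. Suppose that each
$M_i$ has signature $8$ mod $16$, and that $w_2(M_i)$ is the reduction
of a torsion class $b_i\in H^2(M_i;\Z)$. Then the Dehn twist $\delta$ on
$X=M_1\cs M_2$ is not smoothly pseudo-isotopic to the identity.
\end{proposition}

\begin{proof}
Form an oriented $6$-manifold $W$ by attaching $[0,1]\times D^4\times
S^1$ to the disjoint union of $M_1\times D^2$ and $M_2\times D^2$, along
a copy of $D^4\times S^1$ in each boundary. Use the product embedding at
one end, and twist it by the non-trivial loop in $\SO(4)$ at the other.
Then $\partial W$ is the mapping torus of $\delta$.

The manifold $W$ has the homotopy type of $M_1\vee R\vee M_2$. Here $R$
is the $2$-sphere formed by the annulus $[0,1]\times\{0\}\times S^1$ and
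a disk $\{\mathrm{pt}\}\times D^2$ on each side. Its normal bundle has
$w_2\neq0$, because of the twist. Let $t_i$ be the integral class dual
to $M_i\times\{0\}$. It restricts to zero on $M_1$ and $M_2$, and it has
value $\pm1$ on $R$. With $b=b_1+b_2$, we therefore have
\[
 w_2(W)=b+t_1 \pmod 2.
\]

Suppose that $\delta$ is smoothly pseudo-isotopic to the identity. Then
$\partial W$ is diffeomorphic to $X\times S^1$, by a map which is the
identity on one fiber. So we can form a closed smooth $6$-manifold
$N=W\cup(X\times D^2)$. By Rokhlin's theorem each $b_i$ is non-zero.
Thus $\pi=\pi_1(X)$ is a non-trivial free product and has trivial
center. In $\pi_1(\partial W)=\pi\times\Z$, the circle which bounds in
$X\times D^2$ is central and projects to a generator of $\Z$. It
therefore agrees with the circle which bounds in $W$, and so
$\pi_1(N)=\pi_1(W)=\pi$. In particular $b$ extends to a torsion class on
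$N$.

The class $w_2(N)+b+t_1$ vanishes mod $2$ on $W$, so it is a multiple of
the class dual to $X\times\{0\}$. The latter class is $t_1+t_2$ mod $2$,
because a fiber of $\partial W$ is cobordant in $W$ to the union of the
$M_i\times\{0\}$. It follows that $w_2(N)=b+t_i$ mod $2$ for $i=1$ or
$i=2$. So $N$ has a $\mathrm{spin}^c$ structure with first Chern class
$b+t_i$. Since $b$ is torsion and $M_i\times\{0\}$ has trivial normal
bundle, the index of its Dirac operator is
\[
 \frac1{48}\bigl\langle t_i^3-t_i\,p_1(N),[N]\bigr\rangle
 =\pm\frac1{48}\langle p_1(M_i),[M_i]\rangle=\pm\frac{\sigma(M_i)}{16}.
\]
This is not an integer, which is a contradiction.
\end{proof}

We turn to the topological category. We shall use the classification of
Hambleton and Kreck \cite[Theorem~C]{HK}. It says that a closed oriented
topological $4$-manifold with finite cyclic fundamental group is
determined by that group, its intersection form, its Kirby--Siebenmann
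invariant and its $w_2$-type. The $w_2$-type records whether the
manifold is spin and whether its universal cover is spin.

\begin{proposition}\label{prop:top}
Let $Y$ be an Enriques surface. The twist $\delta_Y$ is topologically
pseudo-isotopic to the identity in $Y^\circ$.
\end{proposition}

\begin{proof}
We first find a homotopy. Let $P$ be the quotient of $S^2\times S^2$ by
the antipodal map on both factors. It is a rational homology sphere with
spin universal cover. It is not spin, because the image of the diagonal
has odd self-intersection. There is a topological manifold ${*P}$
homotopy equivalent to $P$ with $\ks({*P})=1$ \cite{Teichner}. Let $Z_0$
be the simply connected manifold with form $-E_8\oplus H$. By the
classification, $Y$ is homeomorphic to ${*P}\cs Z_0$, so it is homotopy
equivalent to $M=P\cs Z_0$. We may take the equivalence to be a
homeomorphism over a ball. It then restricts to a homotopy equivalence
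$h:Y^\circ\to M^\circ$ which is the identity on a collar.

Rotation of the first factor is a circle action on $P$ with a fixed
sphere, so $\delta_P$ is trivial. By Theorem~\ref{thm:simply}(b),
$\delta_M=\delta_P\delta_{Z_0}$ is topologically trivial. Since
$h\delta_Y=\delta_Mh$, the twist $\delta_Y$ is homotopic to the identity
relative to the boundary. We view such a homotopy as a self-equivalence
$\xi$ of $Y^\circ\times I$ which is a diffeomorphism on the boundary. It
is a simple equivalence because $\Wh(\Z/2)=0$, and it has a normal
invariant
\[
 \nu(\xi)\in[(Y^\circ\times I)/\partial,\;G/\Top].
\]

In degrees at most $5$, the only non-zero homotopy groups of $G/\Top$
are $\pi_2=\Z/2$ and $\pi_4=\Z$. The first obstruction to the vanishing
of $\nu(\xi)$ is thus a class
\[
 \kappa(\xi)\in H^2(Y^\circ\times I,\partial)\cong H_3(Y^\circ)=\F,
\]
which is additive under concatenation of homotopies. We claim that it is
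enough to arrange that $\kappa(\xi)=0$. In that case $\nu(\xi)$ comes
from an element of
\[
 H^4(Y^\circ\times I,\partial;\Z)\cong H_1(Y;\Z)=\Z/2.
\]
This element is detected by its reduction mod $2$, which is the
Kirby--Siebenmann class of $\nu(\xi)$. That class is zero: $\xi$ is a
map of smooth manifolds which is a diffeomorphism on the boundary, so
$\nu(\xi)$ lifts to $G/O$. Hence $\nu(\xi)=0$. The surgery group
$L_6(\Z[\Z/2])$ is the image of $L_6(\Z)$
\cite[Theorem~13A.1]{Wall-book}, so it acts trivially on the topological
structure set of the $5$-manifold $Y^\circ\times I$. By the surgery
exact sequence, $\xi$ is homotopic relative to the boundary to a
homeomorphism. This is the required pseudo-isotopy, and the claim is
proved.

It remains to find a homotopy from the identity of $Y^\circ$ to itself
with $\kappa\ne0$, since we can then concatenate it with $\xi$ if
necessary. We construct one on $M^\circ$ first. Projection to the second
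factor makes $P$ an $S^2$-bundle over $\RP^2$. Let $V$ be the preimage
of $\RP^1$, which represents the non-zero class in $H_3(M^\circ)$. A
tubular neighborhood $T$ of $V\times\{\frac12\}$ in $M^\circ\times I$ is
the mapping torus of a diffeomorphism $\mu$ of $S^2\times D^2$, the
product of the antipodal map and a reflection.

Let $\theta_0$ be the self-equivalence of $S^2\times D^2$ obtained by
pinching off a $4$-sphere in the interior and mapping it by the non-zero
element of $\pi_4(S^2)=\Z/2$. Its normal invariant is non-zero in
$H^2(S^2\times D^2,\partial)$. Indeed, this is so even after extending
$\theta_0$ by the identity to $S^2\times S^2$, by
\cite[Theorem~5.1]{CH}. The conjugate $\mu\theta_0\mu^{-1}$ is a pinch
map for the same element, so it is homotopic to $\theta_0$ relative to
the boundary. Thus $\theta_0$ extends to a fiberwise self-equivalence of
$T$, equal to the identity on $\partial T$. Extend this by the identity
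to a self-equivalence $\theta$ of $M^\circ\times I$. Restriction to a
fiber of $T$ shows that $\kappa(\theta)$ is dual to $V$, and so is
non-zero.

The equivalence $h$ carries $\theta$ to a self-homotopy $\theta'$ of the
identity of $Y^\circ$. To compare their invariants, close up $I$ to a
circle. This is injective on the groups containing $\kappa$. With $\bar
h=h\times\mathrm{id}_{S^1}$, we have $\bar h\theta'\simeq\theta\bar h$.
The composition formula for normal invariants \cite[Lemma~2.5]{MTW}
gives
\[
 \kappa(\bar h)+(\bar h^{-1})^*\kappa(\theta')
 =\kappa(\theta)+(\theta^{-1})^*\kappa(\bar h).
\]
The group $H_2(T,\partial T)$ is generated by a disk
$\{\mathrm{pt}\}\times D^2$ in one fiber, and we may assume that
$\theta_0$ fixes this disk. So $\theta$ acts trivially on
$H_2(M^\circ\times S^1,\partial)$, and hence on the dual group $H^2$.
The two terms involving $\kappa(\bar h)$ cancel, and
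$\kappa(\theta')\neq0$.
\end{proof}

We can now turn this pseudo-isotopy into an isotopy, by comparing the
Dehn twist with the diffeomorphisms of Section~\ref{sec:family}.

\begin{proof}[Proof of Theorem~\ref{thm:Dehn}]
Part (a) follows from Proposition~\ref{prop:smooth}. For (b), let
$Y=Y_1$, and let $G_0$ be the pseudo-isotopy from the identity to
$\delta_Y$ given by Proposition~\ref{prop:top}. By
Proposition~\ref{prop:realize} and Example~\ref{ex:S}, there is a
diffeomorphism $g$ of $Y^\circ\cs mS$ and a topological isotopy $G$ from
the identity to $g$ with $\KS(G)=\KS(G_0)$. Then $G^{-1}G_0$ is a
pseudo-isotopy from the identity to $g^{-1}\delta_Y$ with $\KS=0$. Since
$\Wh_2(\Z/2)=0$ \cite{Dunwoody}, Theorem~\ref{thm:smoothing} shows that
$\delta_Y$ is smoothly isotopic to $g$ on $Y^\circ\cs k_1S$ for some
$k_1$. So $\delta_Y$ is topologically isotopic to the identity there.

By the classification, $Y_n\cs kS$ is homeomorphic to $Y\cs Z$, where
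$Z$ is the simply connected manifold with form
$(n-1)(-E_8)\oplus(2n-2+k)H$. If $n+k>k_1$, then $Z$ has $k_1S$ as a
topological summand. The boundary twist of $(Y\cs Z)^\circ$ is
$\delta_Y\delta_Z$. The first factor is topologically trivial by the
previous paragraph, and the second by Theorem~\ref{thm:simply}(b). This
boundary twist is the Dehn twist in the statement, so (b) holds with
$k_0=k_1+1$.

For the last sentence of the theorem, we must allow any choice of
stabilization of $\delta$. The group $\Z/2*\Z/2$ has trivial center. So
a based diffeomorphism which acts trivially on $\pi_1$ and is isotopic
to the identity also acts trivially on $\pi_2$. The remark after
Theorem~\ref{thm:smoothing} therefore applies, and it reduces the
assertion to (a).
\end{proof}

\section{Additional remarks}

\paragraph{The smallest fundamental group.}
If $X$ is simply connected then $\cK(X)=0$. For an Enriques surface $Y$,
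the proof of Theorem~\ref{thm:Dehn} shows that $\delta_Y$ is a non-zero
element of $\cK(Y^\circ)$. Proposition~\ref{prop:kernel} then gives
$\cK(Y^\circ)=\Z/2$. In the other direction, that proposition shows that
ordinary stabilization suffices whenever $H_2(\pi_1(X);\F)=0$. This
includes all finite groups of odd order, with no assumption on $\Wh_2$.

\paragraph{Other summands.}
By Proposition~\ref{prop:smooth}, the Dehn twist on $Y_n\cs Y_n$ remains
smoothly non-trivial after summing with any closed spin $4$-manifold. A
single blow-up makes it trivial. The exceptional sphere has non-zero
$w_2$, so the loop of rotations which defines the twist becomes
null-homotopic in the frame bundle.

\paragraph{What remains open.}
Our argument gives no bound for $k_0$, nor for the number of summands in
Theorem~\ref{thm:main}. For the sum of two Enriques surfaces with no
stabilization, we have shown that the Dehn twist is topologically
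pseudo-isotopic to the identity, but not that it is topologically
isotopic. We have also not determined the kernel of
$H_2(\pi_1(X);\F)\to\cK(X)$ for a general $X$ with spin universal cover.

\begin{thebibliography}{99}

\bibitem{BK} D.~Baraglia and H.~Konno, \emph{Irreducible 4-manifolds can
admit exotic diffeomorphisms}, arXiv:2412.14398.

\bibitem{CH} T.~Cochran and N.~Habegger, \emph{On the homotopy theory of
simply connected four manifolds}, Topology 29 (1990), 419--440.

\bibitem{Dunwoody} M.~J. Dunwoody, \emph{$K_2(\Z\pi)$ for $\pi$ a group
of order two or three}, J. London Math. Soc. (2) 11 (1975), 481--490.

\bibitem{EK} R.~Edwards and R.~Kirby, \emph{Deformations of spaces of
imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds},
Princeton University Press, 1990.

\bibitem{Gabai} D.~Gabai, \emph{3-spheres in the 4-sphere and
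pseudo-isotopies of $S^1\times S^3$}, arXiv:2212.02004.

\bibitem{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal and M.~Powell,
\emph{Pseudo-isotopies of simply connected 4-manifolds},
arXiv:2311.11196.

\bibitem{GN} D.~Galvin and I.~Nonino, \emph{Pseudo-isotopy versus
isotopy for homeomorphisms of 4-manifolds}, arXiv:2506.11905.

\bibitem{Gompf} R.~Gompf, \emph{Stable diffeomorphism of compact
4-manifolds}, Topology Appl. 18 (1984), 115--120.

\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby
calculus}, American Mathematical Society, 1999.

\bibitem{HK} I.~Hambleton and M.~Kreck, \emph{Cancellation, elliptic
surfaces and algebraic structures on certain four-manifolds}, J. Reine
Angew. Math. 444 (1993), 79--100.

\bibitem{Konno} H.~Konno, \emph{Exotic Dehn twists on sums of
4-manifolds, nuclei, and exotic structures}, arXiv:2611.04541.

\bibitem{KK} M.~Krannich and A.~Kupers, \emph{A note on homotopy and
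pseudoisotopy of diffeomorphisms of 4-manifolds}, arXiv:2402.16167.

\bibitem{Kreck-isotopy} M.~Kreck, \emph{Isotopy classes of
diffeomorphisms of $(k-1)$-connected almost-parallelizable
$2k$-manifolds}, Lecture Notes in Math. 763, Springer, 1979, 643--663.

\bibitem{Kreck-exotic} M.~Kreck, \emph{Some closed 4-manifolds with
exotic differentiable structure}, Lecture Notes in Math. 1051, Springer,
1984, 246--262.

\bibitem{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{The Dehn twist on
a sum of two $K3$ surfaces}, Math. Res. Lett. 27 (2020), 1767--1783.

\bibitem{Lin} J.~Lin, \emph{Isotopy of the Dehn twist on $K3\cs K3$
after a single stabilization}, Geom. Topol. 27 (2023), 1987--2012.

\bibitem{MTW} I.~Madsen, L.~Taylor and B.~Williams, \emph{Tangential
homotopy equivalences}, Comment. Math. Helv. 55 (1980), 445--484.

\bibitem{OP} P.~Orson and M.~Powell, \emph{Mapping class groups of
simply connected 4-manifolds with boundary}, arXiv:2207.05986.

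\bibitem{OPR} P.~Orson, M.~Powell and O.~Randal-Williams,
\emph{Smoothing topological pseudo-isotopies of 4-manifolds},
arXiv:2507.16984.

\bibitem{Perron} B.~Perron, \emph{Pseudo-isotopies et isotopies en
dimension quatre dans la cat\'egorie topologique}, Ann. Sci. \'Ecole
Norm. Sup. 19 (1986), 381--397.

\bibitem{Quinn} F.~Quinn, \emph{Isotopy of 4-manifolds}, J. Differential
Geom. 24 (1986), 343--372.

\bibitem{Teichner} P.~Teichner, \emph{On the star-construction for
topological 4-manifolds}, in Geometric topology (Athens, GA, 1993),
American Mathematical Society, 1997, 300--312.

\bibitem{Wall-diff} C.~T.~C. Wall, \emph{Diffeomorphisms of
4-manifolds}, J. London Math. Soc. 39 (1964), 131--140.

\bibitem{Wall-h} C.~T.~C. Wall, \emph{On simply-connected 4-manifolds},
J. London Math. Soc. 39 (1964), 141--149.

\bibitem{Wall-book} C.~T.~C. Wall, \emph{Surgery on compact manifolds},
second edition, American Mathematical Society, 1999.

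\end{thebibliography}

\end{document}
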